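\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,parskip}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem*{Theorem}{Theorem}
\newtheorem*{Question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\fd}{mod}
\newcommand{\lra}{\longrightarrow}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\QQ}{\mathbb Q}
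\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rigid Modules and Extensions]{Rigid Modules and Extensions\\ over One-Dimensional Gorenstein Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finitely presented algebra over a field. It is proved that the finite dimensional $A$-modules embed in the torsionfree modules over a one-dimensional Gorenstein local domain, by an exact functor that is bijective on $\Ext^1$. In characteristic zero, a single domain serves for all algebras defined over $\QQ$. Thus the rigid modules over such domains, which Huneke and Wiegand conjectured to be free, reproduce the rigid modules over arbitrary algebras.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a one-dimensional Gorenstein local domain and $M$ a finitely generated torsionfree $R$-module. One says that $M$ is \emph{rigid} if $\Ext^1_R(M,M)=0$. It is equivalent to ask that $M\otimes_R\Hom_R(M,R)$ be torsionfree; see \cite[Theorem 5.9]{HJ} and \cite{HIW}. Huneke and Wiegand \cite[pp.~473--474]{HW} conjectured that every such module is free. Lindo \cite{Lindo} approached the conjecture through the center of $\End_R(M)$. She proved that a nonzero rigid module has a free summand when this center is Gorenstein, and asked which rigid modules are \emph{balanced}, that is, have center $R$.

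The conjecture was disproved in 2026 by Christensen, Gerko and Iyengar \cite{CGI} and by Pham \cite{Pham}. Each found a rigid ideal with two generators, and Garc\'ia-S\'anchez, Jafari and Ojeda \cite{GJO} give an infinite family of further two-generated examples. This leaves the problem of saying what the rigid modules over such rings can look like. Our main result shows that every pattern of extensions among finite dimensional modules, over any finitely presented algebra, is present; see Theorem \ref{main}. We write $\fd A$ for the category of finite dimensional left $A$-modules.

\begin{Theorem}
Let $k$ be a field and $A$ a finitely presented $k$-algebra, not necessarily commutative. There is a one-dimensional Gorenstein local domain $R$, and an exact functor $F$ from $\fd A$ to finitely generated torsionfree $R$-modules, that induces isomorphisms
\[
\Ext^1_A(N,N')\cong \Ext^1_R(FN,FN')\qquad\text{for all }N,N'\in\fd A.
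\]
The functor preserves indecomposability and reflects isomorphism. The module $FN$ has rank $\dim_kN$ and has no free summand.
\end{Theorem}

The case $A=k$ already contradicts the conjecture. Other choices of $A$ give ideals with any prescribed matrix of lengths of $\Ext^1$, and, in characteristic zero, a domain with indecomposable modules $M_1,M_2,\dots$ of ranks $1,2,\dots$ such that $\Ext^1_R(M_i,M_j)=0$ for all $i,j$. Moreover, the ring can be chosen once and for all; see Theorem \ref{universal}.

\begin{Theorem}
Let $k$ be a field of characteristic zero. There is a one-dimensional Gorenstein local domain $R$ over $k$ into whose torsionfree modules $\fd A$ embeds exactly, with isomorphisms on $\Ext^1$, for \emph{every} finitely presented $k$-algebra $A$ defined over $\QQ$.
\end{Theorem}

Exact embeddings that preserve indecomposability are familiar from the theory of wild curve singularities \cite{DG}. They give no upper bound on $\Ext^1$, and they exist even over hypersurfaces, where the conjecture is true \cite{HW}. The control of $\Ext^1$ is what is new here.

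Our graded rings have the shape used in \cite{CGI}, which is related there to the self-associated point sets of \cite{EP}: they are determined by a self-orthogonal subspace $V$ of a finite dimensional algebra. Our choice of $V$ is different, and so is the proof of rigidity, which needs no machine computation. In Section \ref{rankone} we record the multiplication of $A$ in linear relations among matrices of rank one. This is in the spirit of the von Staudt constructions that underlie Murphy's law \cite{Vakil}. In Section \ref{selfdual} we build $V$ from these matrices and from the first order Reed--Muller code of length eight. Section \ref{graded} computes $\Ext^1$ over the resulting graded ring, Section \ref{domains} passes to a domain, and Section \ref{rigid} contains the applications.

We do not settle the Auslander--Reiten conjecture for commutative Gorenstein rings. Our functor controls $\Ext^1$ only, so it does not transport the noncommutative counterexample of \cite{OAI}.

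\section{Matrices of Rank One}\label{rankone}

Throughout, $k$ is a field and $A$ is a nonzero finitely presented $k$-algebra. Fix a presentation whose relations have degree at most $\ell$, where $\ell\geq1$. Let $B\subseteq A$ be the span of the words of length at most $\ell$, and fix a basis $\cB$ of $B$ containing $1$. Let $B^2\supseteq B$ be the span of the products $ab$ with $a,b\in B$.

\begin{lemma}\label{extend}
Let $H$ be an $A$-bimodule and $d\colon B^2\to H$ a linear map such that $d(ab)=d(a)b+ad(b)$ for $a,b\in \cB$. Then $d$ extends to a derivation $A\to H$.
\end{lemma}

\begin{proof}
Let $A'$ be the quotient of the tensor algebra on $B$ by the relations that identify $1\in B$ with the unit and kill the kernel of $B\otimes_kB\to A$. By induction on length, each word of length at most $\ell$ equals, in $A'$, the product of its letters. Hence $A'$ is generated by the generators of $A$ and satisfies its relations, so $A'=A$. The restriction $d|_B$ extends to a derivation of the tensor algebra, and by hypothesis this derivation kills the relations of $A'$. The induced derivation of $A$ agrees with $d$ on $B^2$.
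\end{proof}

Set $m=40$. For a vector space $H$, write $\Mat(H)$ for the $m\times m$ matrices with entries in $H$. Let $e_i$ be the standard column vectors, $e_j^\top$ the standard row vectors, and $E_{ij}=e_ie_j^\top$.

\begin{definition}
A \emph{point} is a pair $(x,y)$ of a column and a row over $A$ of the form
\[
x=e_i\ \text{ or }\ e_h+ae_i,\qquad y=e_j^\top\ \text{ or }\ e_l^\top+be_j^\top,
\]
where $h\ne i$, $l\neq j$ and $a,b\in\cB$. Its \emph{rows} are the positions of the nonzero entries of $x$, and its \emph{columns} are those of $y$. Its \emph{cross} is the set of pairs $(i,j)$ such that $i$ is one of its rows or $j$ is one of its columns.
\end{definition}

There are finitely many points, and the matrices $xy$ span $\Mat(B^2)$. Each of $x$ and $y$ has an entry equal to $1$.

\begin{proposition}\label{twosided}
Let $H$ be an $A$-bimodule and $\Phi\colon\Mat(B^2)\to\Mat(H)$ a $k$-linear map. Suppose that for every point $(x,y)$, every row $u$ over $A$ with $ux=0$, and every column $v$ over $A$ with $yv=0$, one has
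\begin{equation}\label{tangent}
u\,\Phi(xy)\,v=0 .
\end{equation}
Then there are $\alpha,\beta\in\Mat(H)$ and a derivation $d\colon A\to H$ such that
\[
\Phi(T)=\alpha T+T\beta+d(T)\qquad\text{for all }T\in\Mat(B^2),
\]
where $d$ is applied entrywise.
\end{proposition}

\begin{proof}
The maps $T\mapsto\alpha T+T\beta$ satisfy \eqref{tangent}, so we may subtract them from $\Phi$. Taking standard vectors for $u$ and $v$ shows that $\Phi(xy)$ vanishes off the cross of $(x,y)$.

\emph{Reduction to the case $\Phi(E_{ij})=0$.} Let $h\neq i$ and $l\ne j$. Condition \eqref{tangent} for the point $(e_h+e_i,e_j^\top)$, with $u=e_i^\top-e_h^\top$ and $v=e_l$, reads $\Phi(E_{ij})_{il}=\Phi(E_{hj})_{hl}$. So this element depends only on $j$ and $l$; call it $\beta_{jl}$. Symmetrically, $\alpha_{hi}=\Phi(E_{ij})_{hj}$ depends only on $h$ and $i$. After subtracting the map given by these off-diagonal entries, we have $\Phi(E_{ij})=\phi_{ij}E_{ij}$ for some $\phi_{ij}\in H$. The point $(e_h+e_i,\,e_l^\top+e_j^\top)$, with $u=e_i^\top-e_h^\top$ and $v=e_j-e_l$, gives
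\[
\phi_{ij}-\phi_{il}-\phi_{hj}+\phi_{hl}=0.
\]
Hence $\phi_{ij}=\alpha_{ii}+\beta_{jj}$ for suitable diagonal entries. Subtracting again, we may assume that $\Phi(E_{ij})=0$ for all $i,j$.

\emph{For $a\in\cB$, the matrix $\Theta=\Phi(aE_{ij})$ vanishes off $(i,j)$.} For every $h\neq i$, it equals $\Phi(xy)$ for the point $(e_h+ae_i,e_j^\top)$. Fix $l\ne j$. Then $\Theta_{gl}=0$ for $g\notin\{h,i\}$, and hence, as $h$ is arbitrary, for all $g\neq i$. Taking $u=e_i^\top-ae_h^\top$ and $v=e_l$ gives $\Theta_{il}=a\Theta_{hl}=0$. Thus $\Theta$ vanishes off column $j$. Symmetrically, it vanishes off row $i$. Write $\Theta=d_{ij}(a)E_{ij}$.

\emph{For $a,b\in\cB$, the matrix $\Theta=\Phi(abE_{ij})$ vanishes off $(i,j)$.} For all $h\neq i$ and $l\neq j$, the point $x=e_h+ae_i$, $y=e_l^\top+be_j^\top$ satisfies
\begin{equation}\label{product}
\Phi(xy)=d_{il}(a)E_{il}+d_{hj}(b)E_{hj}+\Theta .
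\end{equation}
If $g\ne i$ and $g'\neq j$, then choosing $h\neq g$ and $l\neq g'$ shows that $\Theta_{gg'}=0$. For $g'\ne j$, choose $l\neq g'$ and take $u=e_i^\top-ae_h^\top$ and $v=e_{g'}$ to get $\Theta_{ig'}=a\Theta_{hg'}=0$. Symmetrically, $\Theta_{gj}=0$ for $g\neq i$.

Thus $\Phi(cE_{ij})=d_{ij}(c)E_{ij}$ for linear maps $d_{ij}\colon B^2\to H$ with $d_{ij}(1)=0$. Apply \eqref{tangent} to \eqref{product}, with $u=e_i^\top-ae_h^\top$ and $v=e_j-e_lb$. The result is
\[
d_{ij}(ab)=d_{il}(a)\,b+a\,d_{hj}(b).
\]
The cases $b=1$ and $a=1$ show that $d_{ij}|_B$ is independent of $i$ and $j$. By the same formula, so is $d_{ij}$. Lemma \ref{extend} completes the proof.
\end{proof}

We also need a one-sided version.

\begin{proposition}\label{onesided}
Let $H$ be a right $A$-module and $\Phi\colon\Mat(B^2)\to H^{1\times m}$ a $k$-linear map such that $\Phi(xy)\in Hy$ for every point $(x,y)$. Then there is a row $g\in H^{1\times m}$ such that $\Phi(T)=gT$ for all $T$.
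\end{proposition}

\begin{proof}
Write $\Phi(E_{ij})=g_{ij}e_j^\top$. The point $(e_i,e_l^\top+e_j^\top)$ shows that $g_{ij}=g_{il}$. After subtracting a map $T\mapsto gT$, we may therefore assume that $\Phi(E_{ij})=0$.

Let $a,b\in\cB$. The points $(e_h+ae_i,e_j^\top)$ and $(e_i,e_l^\top+ae_j^\top)$ show that $\Phi(aE_{ij})$ lies both in $He_j^\top$ and in $H(e_l^\top+ae_j^\top)$. So it is zero. The point $(e_h+ae_i,e_l^\top+be_j^\top)$ now shows that $\Phi(abE_{ij})$ lies in $H(e_l^\top+be_j^\top)$ for every $l\neq j$. Comparing two values of $l$, it is zero too. Hence $\Phi=0$.
\end{proof}

\section{Self-Dual Subspaces}\label{selfdual}

In this section we construct the degree one part of our rings. Let $Q=\{0,1\}^3\subseteq k^3$, and let $\cL$ be the space of affine functions $Q\to k$. It has two properties:
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} a nonzero function in $\cL$ is nonzero at four or more vertices;
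\item\label{L2} for vertices $c\neq c'$, there is a function in $\cL$ with value $1$ at $c$ and $0$ at $c'$.
\end{enumerate}
For \ref{L1}, note that a nonconstant affine function takes two different values on each of some four parallel edges. Property \ref{L2} is clear.

\begin{definition}
A \emph{frame} is a map $\gamma$ from $Q$ to the set of points such that no two of the eight points $\gamma(c)$ have a row in common, and no two have a column in common.
\end{definition}

\begin{remark}\label{frames}
A position $(i,j)$ lies in the crosses of at most two points of a frame. Every point occurs, at any given vertex, in more than one frame.

Any two frames are joined by a sequence of frames in which one vertex is changed at a time. Indeed, together they use at most $32$ rows and $32$ columns. As $m=40$, there is a third frame, made of points $(e_i,e_j^\top)$, that avoids all of these, and each of the two can be changed into it vertex by vertex.
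\end{remark}

Let $\Pi$ be the finite set of pairs $(\gamma,c)$, where $\gamma$ is a frame and $c\in Q$. Give the space $k^\Pi$ of functions on $\Pi$ the standard bilinear form $\langle-,-\rangle$. Consider two subspaces:
\begin{itemize}
\item $W$ consists of the functions $w$ such that $w(\gamma,-)\in\cL$ for every frame $\gamma$;
\item $U$ consists of the functions $(\gamma,c)\mapsto\varphi(xy)$, where $(x,y)=\gamma(c)$ and $\varphi$ is a linear form on $\Mat(B^2)$.
\end{itemize}
Set $C=W+U$. It contains the constant functions.

Now let $\Omega=\Pi\times\{+,-\}$. For $z=(\gamma,c,\pm)\in\Omega$, write $(x_z,y_z)=\gamma(c)$ and $\eps_z=\pm1$. Let $K=k^\Omega=k^\Pi\times k^\Pi$ be the algebra of functions on $\Omega$, and set
\[
\lambda\colon K\lra k,\qquad\lambda(f)=\sum_{z\in\Omega}\eps_zf(z).
\]
Orthogonal complements in $K$ are taken with respect to the nondegenerate form $\lambda(ff')$. For a vector space $H$, we identify $K\otimes_kH$ with the space of functions $\Omega\to H$.

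\begin{lemma}\label{lagrangian}
There is a subspace $V\subseteq K$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $V^\perp=V$;
\item $(f,f)\in V$ if and only if $f\in C$;
\item if $(f,f')\in V$, then $f-f'\in C^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a bilinear form $b$ on $C^\perp$ such that $b(g,g')+b(g',g)=-\langle g,g'\rangle$. This is clear unless $k$ has characteristic two. In that case $\langle g,g\rangle=\langle g,1\rangle^2=0$ on $C^\perp$, and one takes for $b$ the strictly upper triangular part of a Gram matrix. Choose a linear map $s\colon C^\perp\to k^\Pi$ with $\langle sg,g'\rangle=b(g,g')$, and set
\[
V=\{(f+sg+g,\ f+sg)\mid f\in C,\ g\in C^\perp\}.
\]
The pairing of the elements given by $(f,g)$ and $(f',g')$ is $b(g,g')+b(g',g)+\langle g,g'\rangle$, which is zero. Since $\dim_kV=|\Pi|$ is half of $\dim_kK$, this proves (i). The other properties are immediate.
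\end{proof}

Fix such a subspace $V$. By (ii), it contains $1$, and the function $z\mapsto x_zy_z$ belongs to $V\otimes_k\Mat(B^2)$. The next result is the reason for using frames.

\begin{proposition}\label{key}
Let $H$ be a vector space and $\theta\in V\otimes_k\Mat(H)$. Suppose that, for each $z\in\Omega$, the matrix $\theta(z)$ vanishes off the cross of $(x_z,y_z)$. Then there is a linear map $\Phi\colon\Mat(B^2)\to\Mat(H)$ such that $\theta(z)=\Phi(x_zy_z)$ for all $z$.
\end{proposition}

\begin{proof}
Write $\theta=(\theta^+,\theta^-)$. By Lemma \ref{lagrangian}(iii), the restriction of any entry of $\theta^+-\theta^-$ to any frame is orthogonal to $\cL$. It is supported on at most two vertices, so it is zero by \ref{L2}. Thus $\theta^+=\theta^-$, and this function lies in $C\otimes_k\Mat(H)$. That is,
\[
\theta^+(\gamma,c)=\Phi(xy)+w_\gamma(c),\qquad\text{where }(x,y)=\gamma(c),
\]
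for a linear map $\Phi$ and functions $w_\gamma\in\cL\otimes_k\Mat(H)$. It remains to prove that each $w_\gamma$ is zero.

Suppose that $\gamma$ and $\gamma'$ differ only at the vertex $c_0$. For $c\neq c_0$, one has
\[
w_\gamma(c)-w_{\gamma'}(c)=\theta^+(\gamma,c)-\theta^+(\gamma',c),
\]
and this matrix vanishes off the cross of $\gamma(c)$. So each entry of $w_\gamma-w_{\gamma'}$ is supported on at most three vertices, and is zero by \ref{L1}. By Remark \ref{frames}, the function $w=w_\gamma$ is independent of $\gamma$.

Fix a vertex $c$ and a position $(i,j)$. Every point occurs at $c$ in some frame, so $\Phi(xy)_{ij}=-w(c)_{ij}$ for every point $(x,y)$ whose cross does not contain $(i,j)$. Choose distinct $h,h'\neq i$ and $l\neq j$, and apply this to
\[
(e_h,e_l^\top),\qquad(e_{h'},e_l^\top),\qquad(e_h+e_{h'},e_l^\top).
\]
As $\Phi$ is linear, $w(c)_{ij}=2w(c)_{ij}$. Hence $w=0$.
\end{proof}

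\section{Extensions over Graded Gorenstein Rings}\label{graded}

Set $S_j=0$ for $j<0$, and
\[
S_0=k,\qquad S_1=V,\qquad S_2=\Ker\lambda,\qquad S_j=K\ \text{ for }j\geq3 .
\]
Since $\lambda(V\cdot V)=0$, the space $S=\bigoplus_jS_jt^j$ is a graded subalgebra of $K[t]$. It contains $t$, it is finite over $k[t]$, and $S[t^{-1}]=K[t^{\pm1}]$. By construction,
\begin{equation}\label{perp}
S_j^\perp=S_{2-j}\qquad\text{for all }j.
\end{equation}
The following lemma is the analogue of a result in \cite[\S2]{CGI}, where $K$ is a field.

\begin{lemma}
The ring $S$ is Gorenstein of dimension one.
\end{lemma}

\begin{proof}
The ring is free over $k[t]$, so it is Cohen--Macaulay of dimension one. Its canonical module is the graded $k$-dual of the local cohomology module $K[t^{\pm1}]/S$; see \cite[\S3.6]{BH}. By \eqref{perp}, this dual is $S(2)$.
\end{proof}

Let $N\in\fd A$ and set $E=K\otimes_kN$. Viewing elements of $N^m$ as columns, define
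\begin{align*}
\iota&\colon N^m\lra E, & \iota(n)(z)&=y_zn,\\
\pi&\colon E\lra N^m, & \pi(e)&=\sum_{z\in\Omega}\eps_z\,x_z\,e(z).
\end{align*}
The points $(e_i,e_j^\top)$ show that $\iota$ is injective and $\pi$ is surjective. For $v\in V$, one has
\[
\pi(v\,\iota(n))=\sum_z\eps_zv(z)\,x_zy_z\,n=0,
\]
because $z\mapsto x_zy_z$ lies in $V\otimes_k\Mat(B^2)$ and $V=V^\perp$.

\begin{definition}
Let $GN$ be the graded $S$-submodule $M=\bigoplus_{j\geq0}M_jt^j$ of $E[t]$ given by
\[
M_0=\IM\iota,\qquad M_1=\Ker\pi,\qquad M_j=E\ \text{ for }j\geq2.
\]
\end{definition}

Each $M_j$ is an exact functor of $N$, so $G$ is an exact functor.

\begin{lemma}\label{generated}
The $S$-module $M=GN$ is generated by $M_0$.
\end{lemma}

\begin{proof}
Let $H=\Hom_k(N,k)$, a right $A$-module. Every linear form on $E$ can be written as $e\mapsto\sum_z\eps_zf_z(e(z))$ with $f_z\in H$. By \eqref{perp}, it vanishes on $S_jM_0$ if and only if
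\[
(z\mapsto f_zy_z)\in S_{2-j}\otimes_kH^{1\times m}.
\]
Assume this holds for some $j\geq1$. We must show that the form vanishes on $M_j$.

If $j\geq2$, then the function $z\mapsto f_zy_z$ is constant. Each of its coordinates vanishes at some $z$, so the function is zero. Since $y_z$ has an entry $1$, each $f_z$ is zero.

Let $j=1$. Apply Proposition \ref{key} to the matrices $\theta(z)$ whose first row is $f_zy_z$ and whose other rows are zero. It gives a linear map $\Phi\colon\Mat(B^2)\to H^{1\times m}$ with $\Phi(x_zy_z)=f_zy_z$. By Proposition \ref{onesided}, there is a row $g$ with $f_zy_z=gx_zy_z$, and so $f_z=gx_z$, for all $z$. The form is therefore $g\circ\pi$, which vanishes on $M_1$.
\end{proof}

\begin{theorem}\label{gradedmain}
Let $N,N'\in\fd A$, and set $M=GN$ and $M'=GN'$.
\begin{enumerate}[label=(\roman*)]
\item The module $\Hom_S(M,M')$ is zero in negative degrees, and $G$ induces an isomorphism $\Hom_A(N,N')\cong\Hom_S(M,M')_0$.
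\item The module $\Ext^1_S(M,M')$ is concentrated in degree zero, and $G$ induces an isomorphism $\Ext^1_A(N,N')\cong\Ext^1_S(M,M')$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $H=\Hom_k(N,N')$, an $A$-bimodule. Write $E'$, $\iota'$ and $\pi'$ for the data attached to $N'$, and set $P=E'[t^{\pm1}]/M'$. The module $M[t^{-1}]=E[t^{\pm1}]$ is free over $S[t^{-1}]$, so $\Ext^1_S(M,E'[t^{\pm1}])=0$. We get an exact sequence of graded modules
\begin{equation}\label{four}
0\to\Hom_S(M,M')\to(K\otimes_kH)[t^{\pm1}]\to\Hom_S(M,P)\to\Ext^1_S(M,M')\to0 .
\end{equation}
Let $\varphi\colon M\to P$ be a homomorphism of degree $j$. By Lemma \ref{generated}, it is determined by its restriction $M_0\to P_j=E'/M'_j$. Lift this restriction to a linear map into $E'$, and write the lift as
\[
\iota(n)\longmapsto\xi n,\qquad\text{where }(\xi n)(z)=\xi_zn\ \text{ and }\ \xi_z\in H^{1\times m}.
\]
We say that $\xi$ \emph{represents} $\varphi$. For $f\colon\Omega\to H$, the image of $ft^j$ in $\Hom_S(M,P)$ is represented by $\xi_z=f_zy_z$. We now examine the cokernel in \eqref{four} degree by degree.

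\emph{Degrees $j\geq2$.} Here $P_j=0$, so $\varphi=0$.

\emph{Degree $j=1$.} Identify $M_0$ with $N^m$ by $\iota$, and $P_1$ with $(N')^m$ by $\pi'$. Then $\varphi$ is determined by an element of $\Mat(H)$, and $ft$ gives the matrix $\sum_z\eps_zx_zf_zy_z$. Using the points $(e_i,e_l^\top)$, one obtains every matrix in this way. So $\varphi$ maps to zero in $\Ext^1_S(M,M')$.

\emph{Degrees $j<0$.} Fix $z=(\gamma,c,\pm)$. We claim that $\xi_z$ kills the kernel of $y_z\colon N^m\to N$. This kernel is spanned by vectors $n$ of two kinds.
\begin{itemize}
\item The vector $n$ is supported in the columns of $\gamma(c)$, and $y_zn=0$. Then $n$ is killed by the row vector $y$ of every point of $\gamma$. Put $w=1\in\cL$.
\item The vector $n$ is supported in a single column that is not a column of $\gamma(c)$. This column belongs to $\gamma(c')$ for at most one $c'$. By \ref{L2}, choose $w\in\cL$ with $w(c)=1$ and, if $c'$ exists, $w(c')=0$.
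\end{itemize}
In either case, let $v\in K$ equal $w$ on both copies of the frame $\gamma$, and zero elsewhere. Then $v\in V$, $v(z)=1$ and $v\,\iota(n)=0$. Since $\varphi$ is $S$-linear, $v\cdot\xi n$ lies in $M'_{j+1}$, which is $M_0'$ or zero. But $v\cdot\xi n$ vanishes outside $\gamma$, and each point $(e_1,e_l^\top)$ occurs in some other frame. An element of $M'_0=\IM\iota'$ that vanishes outside $\gamma$ is therefore zero. Hence $\xi_zn=0$, as claimed.

It follows that $\xi_z=f_zy_z$ for some $f_z\in H$. So $\varphi$ is the image of $ft^j$, and it maps to zero in $\Ext^1_S(M,M')$.

\emph{Degree $j=0$: surjectivity in (ii).} A derivation $d\colon A\to H$ defines an extension $N_d=N'\oplus N$ of $N$ by $N'$, with action
\[
a(n',n)=(an'+d(a)n,\ an).
\]
This identifies $\Ext^1_A(N,N')$ with the derivations modulo the inner ones. For $e\in M$, let $\varphi_d(e)\in P$ be the class of any $e'$ such that $(e',e)\in GN_d$. Then $GN_d$ is the pullback of $E'[t^{\pm1}]\to P$ along $\varphi_d$. Thus $\varphi_d$ maps to the class of $GN_d$ in \eqref{four}. By the definition of $\iota$, it is represented by $\xi_z=d(y_z)$.

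Now let $\varphi$ be any homomorphism of degree zero, represented by $\xi$. Extend its component $M_1\to P_1\cong(N')^m$ to a linear map on $E$, and write the extension as $e\mapsto\sum_z\eps_z\eta_ze(z)$ with $\eta_z\in H^{m\times1}$. Linearity of $\varphi$ over $S_1$ says that
\[
\sum_z\eps_zv(z)\,(x_z\xi_z-\eta_zy_z)=0\qquad\text{for all }v\in V .
\]
As $V=V^\perp$, the function $\theta(z)=x_z\xi_z-\eta_zy_z$ lies in $V\otimes_k\Mat(H)$. The matrix $\theta(z)$ vanishes off the cross of $(x_z,y_z)$, so $\theta(z)=\Phi(x_zy_z)$ for a linear map $\Phi$, by Proposition \ref{key}. The formula for $\theta$ shows that $\Phi$ satisfies \eqref{tangent}. By Proposition \ref{twosided}, there are $\alpha$, $\beta$ and $d$ such that
\[
x_z\xi_z-\eta_zy_z=\alpha x_zy_z+x_zy_z\beta+d(x_z)y_z+x_zd(y_z).
\]
Taking a row in which $x_z$ has the entry $1$, we find elements $f_z\in H$ with
\[
\xi_z=d(y_z)+f_zy_z+y_z\beta\qquad\text{for all }z.
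\]
The last term gives the map $\iota(n)\mapsto\iota'(\beta n)$, which is zero in $P_0$. Hence $\varphi-\varphi_d$ is the image of $f$, and the class of $\varphi$ is that of $GN_d$.

\emph{Injectivity in (ii), and assertion (i).} Suppose that $\varphi_d$ is the image of an element $f\in K\otimes_kH$. This means that there is a matrix $\beta\in\Mat(H)$ with
\[
d(y_z)=f_zy_z-y_z\beta\qquad\text{for all }z .
\]
For $y_z=e_i^\top$, this says that $\beta$ is diagonal and that $f_z=\beta_{ii}$. For $y_z=e_l^\top+ae_i^\top$, it says that $f_z=\beta_{ll}$ and $d(a)=\beta_{ll}a-a\beta_{ii}$. Taking $a=1$, all the $\beta_{ii}$ equal a single $h\in H$. So $f$ is the constant function $h$, and $d(a)=ha-ah$ for $a\in\cB$. Since $\cB$ generates $A$, the derivation $d$ is inner. This proves (ii).

The case $d=0$ of the same calculation shows that each element of $\Hom_S(M,M')_0$ is a constant function whose value is $A$-linear. Finally, if $ft^j$ maps $M$ into $M'$ and $j<0$, then $f$ kills $M_0$, so $f=0$. This proves (i).
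\end{proof}

\section{One-Dimensional Gorenstein Domains}\label{domains}

The ring $S$ is reduced, with branches indexed by $\Omega$. We now put the same singularity on an integral curve.

\begin{theorem}\label{main}
Let $k$ be a field and $A$ a finitely presented $k$-algebra. There is a one-dimensional Gorenstein local domain $R$, essentially of finite type over $k$ and with residue field $k$, and an exact faithful $k$-linear functor $F$ from $\fd A$ to finitely generated torsionfree $R$-modules, with the following properties for all $N,N'\in\fd A$.
\begin{enumerate}[label=(\roman*)]
\item The functor induces an isomorphism $\Ext^1_A(N,N')\cong\Ext^1_R(FN,FN')$.
\item There is a decomposition
\[
\Hom_R(FN,FN')=F\Hom_A(N,N')\oplus J(N,N'),
\]
where the spaces $J(N,N')$ form an ideal under composition, and $J(N,N)$ lies in the Jacobson radical of $\End_R(FN)$. In particular, $FN$ is indecomposable if and only if $N$ is, and $FN\cong FN'$ if and only if $N\cong N'$.
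\item The module $FN$ has rank $\dim_kN$ and has no free summand. It is not balanced.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $A\ne0$. Choose a smooth integral affine curve $\operatorname{Spec}D_0$ over $k$, with distinct rational points indexed by $\Omega$. The affine line will do when $k$ is infinite, and over a finite field there are curves with arbitrarily many rational points. Let $D$ be the semilocalization of $D_0$ at these points. It is a principal ideal domain. Let $t$ generate its Jacobson radical, so that the completion of $D$ is $K[[t]]$.

Write $\widehat S=\prod_jS_jt^j$, and, for $M=GN$, write $\widehat M=\prod_jM_jt^j$. Set
\[
R=D\cap\widehat S,\qquad FN=(D\otimes_kN)\cap\widehat M .
\]
Then $R\supseteq t^3D$ and $FN\supseteq t^3D\otimes_kN$. Since $D/t^3D=K[t]/(t^3)$, the corresponding quotients are $S/t^3K[t]$ and $M/t^3E[t]$. In particular, $F$ is exact.

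The subalgebra $R\cap D_0$ has finite codimension in $D_0$, so it is of finite type by the Artin--Tate lemma, and $R$ is its localization at the common image of the chosen points. Hence $(R,\fm)$ is a one-dimensional local domain with residue field $k$, and $D$ is finite over $R$. As $t^3D\subseteq\fm\subseteq tD$, the completion of $R$ is $\widehat S$ and that of $FN$ is $\widehat M$. So $R$ is Gorenstein, and $FN$ is torsionfree of rank $\dim_kN$.

(i) The module $\Ext^1_R(FN,FN')$ has finite length, and so does $\Ext^1_S(M,M')$. Flat base change along $R\to\widehat S\leftarrow S$ identifies both with $\Ext^1_{\widehat S}(\widehat M,\widehat{M'})$, compatibly with $F$ and $G$. Now apply Theorem \ref{gradedmain}(ii).

(ii) By flat base change and Theorem \ref{gradedmain}(i), a homomorphism $f\colon FN\to FN'$ is a power series in $t$, with coefficients in $K\otimes_k\Hom_k(N,N')$, whose constant term $\rho(f)$ lies in $\Hom_A(N,N')$. The map $\rho$ respects composition, and $\rho(Fh)=h$. Let $J(N,N')$ be its kernel. If $f\in J(N,N)$, then
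\[
f^6(FN)\subseteq t^6D\otimes_kN\subseteq\fm\,FN .
\]
By Nakayama's lemma, $1-f$ is surjective, hence bijective. So $J(N,N)$ lies in the Jacobson radical. The remaining claims follow by applying $\rho$ to idempotents and to isomorphisms.

(iii) The module $FN$ is stable under $t^2D$, and hence so is each of its direct summands. The ring $R$ is not, because $S_2\neq K$. So $FN$ has no free summand. If $N\neq0$, the center of $\End_R(FN)$ contains $R+t^2D\supsetneq R$; if $N=0$, it is zero.
\end{proof}

\begin{remark}
The domain $R$ is not analytically irreducible: its completion has $|\Omega|$ branches. It has multiplicity $|\Omega|$ and embedding dimension at least $|\Omega|/2$, so it is not a complete intersection.
\end{remark}

\section{Rigid Modules}\label{rigid}

By Theorem \ref{main}, every nonzero rigid module in $\fd A$ yields a counterexample to the conjecture of Huneke and Wiegand. We give two examples, and then remove the dependence of $R$ on $A$.

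\begin{corollary}
Let $k$ be a field and $(a_{ij})$ an $n\times n$ matrix of nonnegative integers. There is a one-dimensional Gorenstein local domain $R$ over $k$, with pairwise nonisomorphic nonprincipal ideals $I_1,\dots,I_n$, such that $\Ext^1_R(I_i,I_j)$ has length $a_{ij}$ for all $i,j$.
\end{corollary}

\begin{proof}
Let $A$ be the path algebra of a quiver whose one-dimensional vertex modules $N_1,\dots,N_n$ satisfy $\dim_k\Ext^1_A(N_i,N_j)=a_{ij}$. Each $FN_i$ is torsionfree of rank one, so it is isomorphic to an ideal.
\end{proof}

\begin{corollary}
Over any field of characteristic zero, there is a one-dimensional Gorenstein local domain $R$ with nonfree indecomposable torsionfree modules $M_1,M_2,\dots$ such that $M_n$ has rank $n$ and
\[
\Ext^1_R(M_i,M_j)=0\qquad\text{for all }i,j\geq1 .
\]
In particular, there is no bound on the number of nonisomorphic indecomposable summands of a rigid torsionfree $R$-module.
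\end{corollary}

\begin{proof}
Take for $A$ the enveloping algebra of $\mathfrak{sl}_2$. It has a simple module of each dimension, and $\fd A$ is semisimple by Weyl's theorem.
\end{proof}

For the rest of this section, $k$ has characteristic zero. We say that a $k$-algebra is \emph{finitely presented over $\QQ$} if it has a finite presentation with rational coefficients.

\begin{definition}
Let $\cU$ be the $k$-algebra with generators
\[
e,\ f,\ h,\quad \delta,\quad \sigma,\ \sigma^{-1},\quad u,\quad p_0,\ p_1,\ p_2,\ p_3,
\]
subject to the following relations. The elements $e,f,h$ satisfy the standard relations of $\mathfrak{sl}_2$, the elements $\sigma$ and $\sigma^{-1}$ are mutually inverse, the $p_r$ are idempotent, and $h$ commutes with $\delta$, with $\sigma h\sigma^{-1}$ and with each $p_r$. In addition,
\begin{gather}
(1-e)u=p_0,\qquad\sigma u=u,\label{rel1}\\
\sigma\delta=\delta\sigma,\qquad(\delta-1)p_1=0,\label{rel2}\\
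(\delta e^2-e\delta e-e^2\delta)p_2=0,\qquad(\delta e^2-e\delta e\delta)p_3=0 .\label{rel3}
\end{gather}
\end{definition}

\begin{proposition}\label{program}
If $A$ is finitely presented over $\QQ$, then there is an exact fully faithful functor $\fd A\to\fd\cU$ whose essential image is closed under extensions.
\end{proposition}

\begin{proof}
Clear denominators in the relations of $A$, and move the negative terms to the other side. Introduce a new generator for each intermediate step in the evaluation of either side, obtaining $0$ as the solution of $a=a+a$. Use fresh copies of the generators for each operation. The result is a presentation with generators $a_0,\dots,a_{n-1}$ and relations
\begin{align*}
a_{s(i)}&=a_i\quad\text{for all }i, & a_i&=1\quad\text{for }i\in\Sigma_1,\\
a_{i+2}&=a_{i+1}+a_i\quad\text{for }i\in\Sigma_2, & a_{i+2}&=a_{i+1}a_i\quad\text{for }i\in\Sigma_3 .
\end{align*}
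Here $s$ is a permutation, whose cycles are the sets of generators to be identified, and the $\Sigma_r$ are sets of indices. Put $\Sigma_0=\{0\}$.

Let $L$ be the simple $\mathfrak{sl}_2$-module of dimension $n$, with a basis of weight vectors $v_i=e^iv_0$ for $0\le i<n$. For $N\in\fd A$, let $\mathfrak{sl}_2$ act on $L\otimes_kN$ through $L$. Let $p_r$ be the projection onto the weight spaces with index in $\Sigma_r$, and set
\[
\delta(v_i\otimes\nu)=v_i\otimes a_i\nu,\qquad\sigma(v_i\otimes\nu)=v_{s(i)}\otimes\nu,\qquad u=(1-e)^{-1}p_0 .
\]
Then $u(v_0\otimes\nu)=\sum_iv_i\otimes\nu$, so \eqref{rel1} holds. Relations \eqref{rel2} and \eqref{rel3} say exactly that the operators $a_i$ satisfy the relations of $A$. We obtain an exact functor to $\fd\cU$. It is fully faithful, since an $\mathfrak{sl}_2$-linear map $L\otimes_kN\to L\otimes_kN'$ has the form $1\otimes g$, and it commutes with $\delta$ only when $g$ is $A$-linear.

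Consider an extension of $L\otimes_kN$ by $L\otimes_kN'$ in $\fd\cU$. By Weyl's theorem, it has the form $L\otimes_kN''$ as an $\mathfrak{sl}_2$-module, where $N''$ is an extension of the vector spaces $N$ and $N'$. The operators $p_r$ and $\sigma h\sigma^{-1}$ are diagonalizable and preserve each weight space $v_i\otimes N''$. Each of them induces one and the same scalar on $v_i\otimes N'$ and on $v_i\otimes N$, so it acts by that scalar on $v_i\otimes N''$. It follows that $p_r$ and $u$ are given by the formulas above, and that
\[
\sigma(v_i\otimes\nu)=v_{s(i)}\otimes w_i\nu
\]
for some automorphisms $w_i$ of $N''$. The relation $\sigma u=u$ forces $w_i=1$. Finally, $\delta$ acts on $v_i\otimes N''$ by an operator $a_i$, and \eqref{rel2} and \eqref{rel3} make $N''$ an $A$-module.
\end{proof}

\begin{theorem}\label{universal}
Let $k$ be a field of characteristic zero. There is a one-dimensional Gorenstein local domain $R$, essentially of finite type over $k$, with the following property. For every $k$-algebra $A$ that is finitely presented over $\QQ$, there is an exact faithful functor from $\fd A$ to finitely generated torsionfree $R$-modules without free summands that satisfies (i) and (ii) of Theorem \ref{main}.
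\end{theorem}

\begin{proof}
Let $R$ and $F$ be given by Theorem \ref{main} for the algebra $\cU$, and compose $F$ with the functor of Proposition \ref{program}. The latter is bijective on $\Hom$ and on $\Ext^1$, because it is exact and fully faithful and its essential image is closed under extensions.
\end{proof}

\begin{corollary}
Let $R$ be the domain of Theorem \ref{universal} for $k=\QQ$. For every finite dimensional $\QQ$-algebra $\Lambda$, there is a rigid torsionfree $R$-module $M$ without free summands such that $\End_R(M)/J\cong\Lambda$ for an ideal $J$ in the Jacobson radical.
\end{corollary}

\begin{proof}
Take $A=\Lambda^{\mathrm{op}}$, and let $M$ be the image of the free $A$-module of rank one.
\end{proof}

Our construction depends on having many branches, and it says nothing about the vanishing of higher extensions. This suggests two problems.

\begin{Question}
In Theorem \ref{main}, can $R$ be taken to be a complete domain with residue field $k$?
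\end{Question}

\begin{Question}
For which self-injective algebras $A$ is there an exact functor from $\fd A$ to maximal Cohen--Macaulay modules over a commutative Gorenstein local ring that induces isomorphisms on $\Ext^i$ for all $i\geq1$?
\end{Question}

\begin{thebibliography}{99}

\bibitem{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, Cambridge Studies in Advanced Mathematics, vol.~39, Cambridge University Press, 1993.

\bibitem{CGI} L.~W.~Christensen, A.~Gerko and S.~B.~Iyengar, \emph{Some non-principal rigid ideals in Gorenstein domains of dimension one}, arXiv:2608.21666 (2026).

\bibitem{DG} Yu.~A.~Drozd and G.-M.~Greuel, \emph{Tame-wild dichotomy for Cohen--Macaulay modules}, Math. Ann. \textbf{294} (1992), 387--394.

\bibitem{EP} D.~Eisenbud and S.~Popescu, \emph{The projective geometry of the Gale transform}, J. Algebra \textbf{230} (2000), 127--173.

\bibitem{GJO} P.~A.~Garc\'ia-S\'anchez, R.~Jafari and I.~Ojeda, \emph{Two-generated Huneke--Wiegand ideals: effective criteria and structural restrictions}, arXiv:2612.16488 (2026).

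\bibitem{HIW} C.~Huneke, S.~B.~Iyengar and R.~Wiegand, \emph{Rigid ideals in Gorenstein rings of dimension one}, Acta Math. Vietnam. \textbf{44} (2019), 31--49.

\bibitem{HJ} C.~Huneke and D.~A.~Jorgensen, \emph{Symmetry in the vanishing of Ext over Gorenstein rings}, Math. Scand. \textbf{93} (2003), 161--184.

\bibitem{HW} C.~Huneke and R.~Wiegand, \emph{Tensor products of modules and the rigidity of Tor}, Math. Ann. \textbf{299} (1994), 449--476.

\bibitem{Lindo} H.~Lindo, \emph{Trace ideals and centers of endomorphism rings of modules over commutative rings}, J. Algebra \textbf{482} (2017), 102--130.

\bibitem{OAI} OpenAI, \emph{An explicit counterexample to the Auslander--Reiten conjecture}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Pham} S.~Pham, \emph{A counterexample to the Huneke--Wiegand conjecture}, arXiv:2609.07615 (2026).

\bibitem{Vakil} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

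\end{thebibliography}

\end{document}
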